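\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\vH}{\mathcal H}
\newcommand{\vA}{\mathcal A}
\newcommand{\vO}{\mathcal O}
\newcommand{\D}{\mathbf D}
\newcommand{\inp}[1]{\langle #1\rangle}
\newcommand{\sn}[1]{[\![#1]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator*{\slim}{s-lim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Completeness at the critical decay rate]{Asymptotic completeness of $N$-body systems at the critical decay rate $\sqrt3-1$}
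\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove existence and completeness of the Dollard wave operators for any
number of quantum particles whose pair potentials decay exactly at the
Enss--Derezi\'nski rate $|x|^{-(\sqrt3-1)}$. The long-range parts are symbols
that are asymptotically analytic along rays. This covers homogeneous tails of
any sign and size, and all symbols of this order that are
$o(|x|^{-(\sqrt3-1)})$. For arbitrary symbols of the critical order we obtain
completeness in the channels whose clusters separate fast enough. For repulsive
tails the results extend to every exponent above $2/3$. The main step is a
Rellich type bound for threshold states, proved by unique continuation in time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a Euclidean space with a finite family of collision subspaces. This
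paper concerns the large time behaviour of the $N$-body Schr\"odinger operator
\begin{align*}
H=\tfrac12p^2+\sum_bV_b(x^b);\quad p=-\ii\nabla,
\end{align*}
on $\vH=L^2(X)$, for potentials decaying like $|x^b|^{-\mu}$. Asymptotic
completeness says that every state breaks up into independently moving bound
clusters. It was proved for $\mu>1$ by Sigal and Soffer \cite{SS1}, see also
\cite{Gr}. For $\mu>\sqrt3-1$ it was proved by Enss \cite{En} for three
particles and by Derezi\'nski \cite{De} for any number, see also \cite{DG,SS3}.
It can fail for $\mu<1/2$ \cite{Ya2}. For $\mu\le\sqrt3-1$ the known results
need further hypotheses, such as sign conditions on the potentials of three
particles \cite{Ge,Sk1,Wa} or decay of the eigenfunctions of subsystems. The
state of the problem is described in \cite[Subsection 2.1]{Sk2} and \cite{So}.

We treat the critical exponent $\mu=\sqrt3-1$. Theorem~\ref{thm:main} gives
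completeness for every $N$, with no condition on signs, coupling constants or
eigenfunctions. It applies in particular to the pure powers, see
Corollary~\ref{cor:power}. It assumes a regularity of the tails along rays, and
Theorem~\ref{thm:fast} states what we can prove without that assumption. The
method resembles the stationary theory of Ito and Skibsted \cite{IS}, as
explained in Subsection~\ref{subsec:main}.

\subsection{Setting and known results}

\subsubsection{Basic setting}

Let $\{X_a\}_{a\in\vA}$ be a finite family of subspaces of $X$ that is closed
under intersection and contains $X$ and $\{0\}$. Put $X^a=X_a^\perp$ and write
$x=x_a+x^a$. We write $b\le a$ if $X_b\supseteq X_a$. Each $V_b$ is a real
function on $X^b$, and $V_b=0$ if $X^b=\{0\}$. Particles with pair interactions
fit this setting once the centre of mass is removed.

\begin{cond}\label{cond:1}
There are $\mu\in(2/3,1)$, $\epsilon>0$ and splittings
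$V_b=V_b^{\rm s}+V_b^{\rm l}$ into real functions such that, with
$\nu=2/\mu-1$:
\begin{enumerate}
\item On $L^2(X^b)$ the operator $V_b^{\rm s}(1-\Delta)^{-1}$ is compact and
$\inp{y}^{\nu+\epsilon}V_b^{\rm s}(1-\Delta)^{-1}$ is bounded.
\item $V_b^{\rm l}$ is smooth, and
$|\partial^\alpha V_b^{\rm l}(y)|\le C_\alpha\inp{y}^{-\mu-|\alpha|}$ for all
$\alpha$.
\item\label{item:sign} $-\nabla V_b^{\rm l}(y)=h_b(y)y+O(\inp{y}^{-\nu})$ for
some function $h_b\ge0$.
\end{enumerate}
\end{cond}

For $\mu=\sqrt3-1$ we have $\nu=\sqrt3=1+\mu$. Then (\ref{item:sign}) holds
automatically with $h_b=0$, and Condition~\ref{cond:1} is the usual long-range
hypothesis at the critical exponent. For smaller $\mu$, (\ref{item:sign}) says
that the leading part of the force is repulsive.

\begin{cond}\label{cond:2}
In addition to Condition~\ref{cond:1}, there is $M>0$ such that for all $b$ and
all $k\ge1$
\begin{align}\label{eq:an}
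\limsup_{|y|\to\infty}\,|y|^{1+\mu+k}\,\bigl|\partial_{|y|}^k\nabla V_b^{\rm l}(y)\bigr|\le M^{k+1}k!.
\end{align}
\end{cond}

\begin{example}\label{ex}
The bound \eqref{eq:an} is preserved under sums. It holds for tails
$c(y/|y|)|y|^{-\mu}$ with any smooth $c$, and for $|y|^{-\mu}\cos\ln|y|$. It
also holds for every symbol of order $-\mu$ that is $o(|y|^{-\mu})$, since then
the left-hand side vanishes by interpolation. In particular it holds for all
symbols of lower order, so that Condition~\ref{cond:2} with $\mu=\sqrt3-1$
includes the smooth Enss--Derezi\'nski class.
\end{example}

For $a\in\vA$ we set
\begin{align*}
H^a=\tfrac12(p^a)^2+\sum_{b\le a}V_b,\quad H_a=H^a+\tfrac12p_a^2,\quad
I_a(x)=\sum_{b\not\le a}V_b^{\rm l}(x^b).
\end{align*}
The operator $H^a$ on $L^2(X^a)$ again satisfies Condition~\ref{cond:1}. Let
$\Pi^a$ be the projection onto its pure point subspace, also regarded as an
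operator on $\vH$. The sets
\begin{align*}
Z_a=\{v\in X_a\,|\,v^b\ne0\text{ for all }b\not\le a\}
\end{align*}
form a partition of $X$. Two $\vH$-valued functions of $t$ are
\emph{asymptotic} if their difference tends to $0$ as $t\to\infty$. A function
$\psi(t)$ has \emph{velocity in} a compact set $K$ if
$1_{\{x/t\notin O\}}\psi(t)\to0$ for every neighbourhood $O$ of $K$.

\subsubsection{Results used from the literature}

We use two known theorems. Neither requires $\mu>\sqrt3-1$. The first gives the
asymptotic velocity and asymptotic clustering, see \cite{De} and
\cite[Chapter 6]{DG}. It rests on the propagation estimates of \cite{Gr}.

\begin{thm}\label{thm:cluster}
Suppose Condition~\ref{cond:1}.
\begin{enumerate}[(i)]
\item There is a vector $P^+$ of commuting self-adjoint operators such that
$\e^{\ii tH}g(x/t)\e^{-\ii tH}\to g(P^+)$ strongly as $t\to\infty$, for all
$g\in C_{\rm c}(X)$. The projection $1_{\{0\}}(P^+)$ is the projection onto the
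pure point subspace of $H$.
\item Let $K\subseteq Z_a$ be compact. Let $j\in C_{\rm c}^\infty(X)$ be real,
equal to $1$ near $K$, and zero near every $X_b$ with $b\not\le a$. Put
$I(t,x)=j(x/t)I_a(x)$. Then any solution with velocity in $K$ of one of the
equations
\begin{align*}
\ii\partial_t\psi=H\psi,\qquad \ii\partial_t\psi=(H_a+I(t,x))\psi
\end{align*}
is asymptotic to a solution of the other.
\end{enumerate}
\end{thm}

The second is the Mourre estimate \cite{FH}. Let $A_0=\Re(x\cdot p)$. The
commutator $\ii[H,A_0]$ is a bounded form on the domain of $H$.

\begin{thm}\label{thm:mourre}
Suppose Condition~\ref{cond:1}. There is a closed countable set
$\mathcal T\subseteq\R$ such that each point of $\R\setminus\mathcal T$ has a
neighbourhood $O$ with $1_O(H)\,\ii[H,A_0]\,1_O(H)\ge c1_O(H)$ for some $c>0$.
\end{thm}

\subsection{Main results}\label{subsec:main}

\subsubsection{Completeness}

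The Dollard evolution in the channel $a$ is $\e^{-\ii S_a(t)}$, where
\begin{align*}
S_a(t)=tH_a+\int_0^tI_a(sp_a)\,\dd s.
\end{align*}

\begin{thm}\label{thm:main}
Suppose Condition~\ref{cond:2}. Then the wave operators
\begin{align}\label{eq:wave}
\Omega_a^\pm=\slim_{t\to\pm\infty}\e^{\ii tH}\e^{-\ii S_a(t)}\Pi^a
\end{align}
exist, $\Ran\Omega_a^+=\Ran1_{Z_a}(P^+)$, and
$\vH=\bigoplus_{a\in\vA}\Ran\Omega_a^\pm$.
\end{thm}

The summand with $X_a=\{0\}$ consists of the bound states of $H$. With
Example~\ref{ex} we get the following special case, for which we know no
earlier proof when $N\ge4$.

\begin{corollary}\label{cor:power}
Asymptotic completeness holds for any $N$ particles in $\R^d$, $d\ge2$, with
arbitrary masses and pair potentials $c_{ij}|x_i-x_j|^{-(\sqrt3-1)}$,
$c_{ij}\in\R$.
\end{corollary}

Theorem~\ref{thm:main} also covers the potentials
$c_{ij}|x_i-x_j|^{-\mu}+c'_{ij}|x_i-x_j|^{-1}$ in $\R^3$ with $2/3<\mu<1$,
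$c_{ij}\ge0$ and $c_{ij}'\in\R$. Without \eqref{eq:an} we have the following.

\begin{thm}\label{thm:fast}
Suppose Condition~\ref{cond:1}. There is $v_0>0$ such that, with
\begin{align*}
Z_a'=\{v\in X_a\,|\,|v^b|>v_0\text{ for all }b\not\le a\},
\end{align*}
the limit $\Omega_a^+$ exists on $\Ran1_{Z_a'}(p_a)$ and maps this space onto
$\Ran1_{Z_a'}(P^+)$.
\end{thm}

\subsubsection{Method}

A cluster that does not break up has size at most of order $t^{2/(2+\mu)}$
\cite{De}, and the other clusters exert on it a force of order $t^{-1-\mu}$.
The product of the two is integrable exactly when $\mu>\sqrt3-1$. The known
proofs rest on this integrability, and so they need at least a Dini type gain
over the critical decay, cf.\ the integral conditions of \cite{DG}. At the
critical exponent the perturbation has size $C/t$, with $C$ arbitrarily large.

A similar loss of integrability is overcome in \cite{IS} for one-body operators
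on manifolds. There the convexity of an escape function gives radiation
condition bounds. These bounds control only quadratic forms, and the strong
limits are recovered with the help of a norm identity. Finally a Rellich
theorem shows that a solution whose averages vanish in one end is zero. We
take analogous steps for the internal motion of a cluster at a threshold
energy.
\begin{enumerate}[(a)]
\item An escape function on the scale $t^\mu$ gives a radiation condition bound
in the outer region $|x|>Lt^\mu$ (Proposition~\ref{prop:rad}).
\item After averaging over $\ln t$, a threshold state is analytic in time. Each
point of space lies in the outer region at early times, so the vanishing of the
averages spreads from that region to all smaller scales
(Proposition~\ref{prop:rellich}).
\item The resulting bound is only square integrable in $\ln t$, but it controls
the perturbation as a form, and this is enough
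(Subsection~\ref{subsec:internal}).
\end{enumerate}
Step (a) is a version, at the exact scale, of Derezi\'nski's argument
\cite{De}. It uses Yafaev's construction of convex functions \cite{Ya1}. The
use of the asymptotic energy to localize near thresholds goes back to Sigal and
Soffer \cite{SS2,SS3}. The new step is (b), which is in the spirit of
Holmgren's uniqueness theorem.

\section{Preliminaries}

From now on we assume Condition~\ref{cond:1}. The Sobolev spaces on $X$ are
denoted by $\vH^s$, so that $H$ has domain $\vH^2$. We write
$\inp{T}_\psi=\inp{\psi,T\psi}$ and $\Re T=(T+T^*)/2$. The symbol $\vO(t^m)$
stands for a form on $\vH^2$ of norm at most $Ct^m$. The number $\epsilon>0$
may decrease from line to line. We fix a smooth non-increasing function $\chi$
with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Fourier transforms
are normalized by $h(z)=\int\hat h(k)\e^{\ii kz}\,\dd k$.

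\subsection{Escape function}

\begin{lemma}\label{lem:r}
There are a smooth convex function $r$ on $X$ and $c>0$ such that:
\begin{enumerate}[(i)]
\item $\inp x\le r\le2\inp x$, $r$ is a symbol of order $1$, and
$r-x\cdot\nabla r$ is a symbol of order $-1$.
\item For every $b$ we have $x^b\cdot\nabla r\ge0$, and $(\nabla r)^b=0$ where
$|x^b|<c\inp x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_a=\dim X_a$ and let $\delta>0$ be small. For $s\in(0,\infty)^\vA$ let
$m(s)$ be the average of $\max_a(1+\delta_a)s_a$, where the $\delta_a$ are
independent with smooth densities supported in
$[\delta^{d_a+1},2\delta^{d_a+1}]$. Then $m$ is smooth, convex, homogeneous of
degree one and non-decreasing in each variable. It does not depend on $s_a$
where $s_a<\frac12\max_bs_b$. Put $r(x)=m((\inp{x_a})_{a\in\vA})$. This
function is convex, and
\begin{align}\label{eq:gradr}
\nabla r=\sum_a(\partial_am)\frac{x_a}{\inp{x_a}},\qquad
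r-x\cdot\nabla r=\sum_a\frac{\partial_am}{\inp{x_a}}.
\end{align}
Only indices with $\inp{x_a}\ge\inp x/2$ contribute, and (i) follows.

Suppose $\partial_am\ne0$ at $x$, so that $a$ attains the maximum for some
choice of the parameters. Then $(1+\delta_a)\inp{x_a}\ge\inp x$, which gives
$|x^a|^2\le4\delta^{d_a+1}\inp x^2$. If $b\le a$, then $x_a\perp X^b$. If
$b\not\le a$, then $X_{a'}:=X_a\cap X_b$ has dimension less than $d_a$. In that
case $(1+\delta_{a'})\inp{x_{a'}}\le(1+\delta_a)\inp x$ gives
$|x^{a'}|^2\ge\frac14\delta^{d_a}\inp x^2$. Since
$|x^{a'}|\le C(|x^a|+|x^b|)$, we get for small $\delta$
\begin{align*}
|x^b|\ge2\delta^{(d_a+1)/2}\inp x\ge|x^a|,\qquad
x^b\cdot x_a=|x^b|^2-x^b\cdot x^a\ge0.
\end{align*}
Now (ii) follows from \eqref{eq:gradr}.
\end{proof}

\subsection{Time-dependent Hamiltonians}

We call a smooth real function $W$ on $[1,\infty)\times X$ \emph{admissible} if
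$t\mapsto W(t,\cdot)\in L^\infty$ is $C^1$ and
\begin{align}\label{eq:adm}
t^\mu|W|+t^{1+\mu}\bigl(|\partial_tW|+|\nabla W|\bigr)\le C.
\end{align}
In this subsection and in Subsection~\ref{subsec:rad}, constants depend on $W$
only through the constant in \eqref{eq:adm}. Let $U(t)$ be the propagator of
$H+W(t)$ with $U(1)=1$, and let $\D=\partial_t+\ii[H+W,\cdot\,]$ be the
Heisenberg derivative. The asymptotic energy
\begin{align*}
H^+=H+W(1)+\int_1^\infty U(t)^*(\partial_tW)U(t)\,\dd t
\end{align*}
is self-adjoint on $\vH^2$, and
\begin{align}\label{eq:H+}
\|U(t)^*HU(t)-H^+\|\le Ct^{-\mu}.
\end{align}
In particular $U(t)$ and $U(t)^*$ are uniformly bounded on $\vH^s$ for
$|s|\le2$.

A solution $\psi(t)=U(t)\psi$, or its initial value $\psi$, is called
\emph{slow} if
\begin{align}\label{eq:slow}
\liminf_{t\to\infty}\,\bigl\|x^2(t^2+x^2)^{-1}\psi(t)\bigr\|=0.
\end{align}
The commutator of $x^2(t^2+x^2)^{-1}$ with a resolvent of $H$ tends to zero. By
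\eqref{eq:H+} the resolvents of $H^+$ therefore preserve slowness. Hence every
slow vector is a limit of slow vectors in $\vH^2$.

We shall use the following standard remark several times. Let $\Phi(t)$ be
symmetric and uniformly bounded from $\vH^2$ to $\vH$, and suppose that
$\D\Phi=Y(t)+\vO(t^{-1-\epsilon})$ with $Y(t)\ge0$. Integration gives
\begin{subequations}
\begin{align}\label{eq:kato1}
\int_1^\infty\inp{Y(t)}_{U(t)\psi}\,\dd t\le C\|\psi\|_{\vH^2}^2.
\end{align}
If \eqref{eq:kato1} also holds for a propagator $\tilde U$, then by the
Cauchy--Schwarz inequality, for each $\psi\in\vH^2$,
\begin{align}\label{eq:kato2}
\lim_{T\to\infty}\ \sup_{\|\phi\|_{\vH^2}\le1}\
\int_T^\infty\bigl|\inp{\tilde U(t)\phi,Y(t)U(t)\psi}\bigr|\,\dd t=0.
\end{align}
\end{subequations}

For the rest of the paper $\xi=x/t^\mu$. For a constant $L_0>0$ we put
\begin{align*}
g_t=t^\mu(r(\xi)-L_0),\qquad B_t=\D g_t=\partial_tg_t+\Re(\nabla r(\xi)\cdot p).
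\end{align*}
The operator $B_t$ is essentially self-adjoint on $C_{\rm c}^\infty(X)$ and
uniformly bounded from $\vH^2$ to $\vH^1$. The group $\e^{\ii sB_t}$ acts by
composition with the flow of $\nabla r(x/t^\mu)$ and multiplication by a smooth
factor. It moves supports by at most $C|s|$, and it is uniformly bounded on
$\vH^2$ as long as $|s|/t^\mu$ stays bounded.

\begin{lemma}\label{lem:DB}
One can choose $L_0$, depending only on $H$, such that
\begin{align*}
\D B_t=Y_t+\vO(t^{\mu-2-\epsilon}).
\end{align*}
Here $Y_t\ge0$ is a second order differential operator that does not depend on
$W$, and $[B_t,[B_t,Y_t]]=\vO(t^{-3\mu})$.
\end{lemma}

\begin{proof}
A direct computation gives $\D B_t=Y_t+Y_t'$ with
\begin{align*}
Y_t&=t^{-\mu}(p-\mu x/t)\cdot\nabla^2r(\xi)(p-\mu x/t)\\
&\quad+\mu(1-\mu)t^{\mu-2}\bigl(L_0-r(\xi)+\xi\cdot\nabla r(\xi)\bigr)
-\sum_b\nabla r(\xi)\cdot\nabla V_b^{\rm l},\\
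Y_t'&=-\tfrac14t^{-3\mu}\Delta^2r(\xi)-\nabla r(\xi)\cdot\nabla W
+\sum_b\ii[V_b^{\rm s},B_t].
\end{align*}
The terms with $V_b$ involve only $(\nabla r(\xi))^b$, which is supported in
$|x^b|\ge ct^\mu$. Note that $\mu\nu=2-\mu$. Expanding the commutator we get
$[V_b^{\rm s},B_t]=\vO(t^{-\mu(\nu+\epsilon)})$. Since $\mu>1/2$, it follows
that $Y_t'=\vO(t^{\mu-2-\epsilon})$. By Condition~\ref{cond:1}
(\ref{item:sign}) and Lemma~\ref{lem:r} (ii),
\begin{align*}
-\nabla r(\xi)\cdot\nabla V_b^{\rm l}\ge-Ct^{-\mu\nu}=-Ct^{\mu-2}.
\end{align*}
Hence $Y_t\ge0$ if $L_0$ is large.

The function $\nabla^2r(\xi)\xi$ is a symbol of order $-2$ in $\xi$. So the
$x$-derivatives of order $k\ge0$ of the coefficients of $Y_t$ are
$O(t^{-\mu-\mu k})$. Those of $B_t$ are $O(t^{-\mu k})$. Each commutator with
$B_t$ therefore gives a second order operator with a further factor $t^{-\mu}$.
\end{proof}

\begin{lemma}\label{lem:B0}
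If $\psi\in\vH^2$ is slow, then $\|B_t\psi(t)\|\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\phi\in\vH^2$. By Lemma~\ref{lem:DB} and \eqref{eq:kato2} the vectors
$U(t)^*B_tU(t)\phi$ converge in $\vH^{-2}$. They are bounded in $\vH^1$, so they
converge in $\vH$, say to $B^+\phi$. The operator $B^+$ is symmetric. For
$\phi\in C_{\rm c}^\infty(X)$, integration of $\D g_t=B_t$ gives
$t^{-1}U(t)^*g_tU(t)\phi\to B^+\phi$. Let $t\to\infty$ along a sequence that
realizes \eqref{eq:slow}. Then for every $\delta>0$
\begin{align*}
|\inp{B^+\phi,\psi}|=\lim\bigl|\inp{t^{-1}g_tU(t)\phi,1_{\{|x|\le\delta t\}}\psi(t)}\bigr|
\le2\delta\|\phi\|\|\psi\|.
\end{align*}
Thus $B^+\psi=0$.
\end{proof}

\section{Slow solutions and asymptotic completeness}

We fix $L_0$ as in Lemma~\ref{lem:DB} and set
\begin{align*}
L=L_0+3/\mu,\qquad\Lambda=L+2.
\end{align*}
These numbers depend only on $H$. Theorems~\ref{thm:main} and \ref{thm:fast}
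will be obtained by applying the next result to the operators $H^a$.

\begin{thm}\label{thm:internal}
Let $W$ be admissible, with $W(t,x)=F(t)\cdot x+O(t^{-2-\mu}|x|^2)$ and
$|F^{(k)}(t)|\le C_kt^{-1-\mu-k}$ for all $k\ge0$. Put
\begin{align*}
M_k=\limsup_{t\to\infty}t^{1+\mu+k}|F^{(k)}(t)|/k!,
\end{align*}
and suppose that one of the following holds:
\begin{enumerate}
\item\label{item:an} There is $M>0$ with $M_k\le M^{k}$ for all $k\ge1$.
\item\label{item:small} $M_1\le(30\Lambda^2)^{-1}$.
\end{enumerate}
Then for every slow solution, $\e^{\ii tH}\psi(t)$ converges to a vector in the
pure point subspace of $H$. Every vector in that subspace is such a limit.
\end{thm}

\subsection{Radiation condition bounds}\label{subsec:rad}

In this subsection $W$ is any admissible function. Choose a real
$G\in C_{\rm c}^\infty((1,2))$ with $\int G^2=1$. For $\tau\ge1$ define the
real function $G_\tau$ by $\hat G_\tau(k)=\chi(|k|/\tau^{1/4})\hat G(k)$, and
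put
\begin{align*}
Q(z)=-\int_z^\infty G^2,\qquad Q_\tau(z)=-\int_z^\infty G_\tau^2.
\end{align*}
Thus $Q=-1$ on $(-\infty,1]$ and $Q=0$ on $[2,\infty)$. The functions
$G_\tau-G$ and $\partial_\tau G_\tau$ are $O(\tau^{-\infty})$ in the Schwartz
space. Hence $Q_\tau-Q$ and $\partial_\tau Q_\tau$ are uniformly
$O(\tau^{-\infty})$. The truncation ensures that we only meet $\e^{\ii sB_t}$
with $|s|\le4t^{5/4-\mu}=o(t^\mu)$. We write
\begin{align*}
A_t=t^{1-\mu}B_t,\qquad\Theta(t)=Q_t(A_t).
\end{align*}

Let $f$ be smooth and non-decreasing, with $f=0$ near $(-\infty,0]$, $f=1$ near
$+\infty$, and $\kappa:=(ff')^{1/2}$ smooth. Below $f$ and $\kappa$ are
evaluated at
\begin{align*}
\sigma=t^\mu(r(\xi)-L)/\varrho.
\end{align*}
Here $\varrho=t^\mu$, unless we say that $\varrho$ is a constant. In the latter
case we only consider times with $t^\mu\le\varrho$.

\begin{lemma}\label{lem:mono}
Each of the Heisenberg derivatives
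\begin{align*}
\D\,Q_\tau(\tau^{1-\mu}B_t)\ \ (\tau\le t\text{ fixed}),\qquad\D\,\Theta,\qquad
\D(f\Theta f)
\end{align*}
is the sum of a non-negative form independent of $W$ and a term
$\vO(t^{-1-\epsilon})$, uniformly in $\tau$ and $\varrho$. For $\varrho=t^\mu$
the non-negative part of the last one is at least
$-2t^{-1}\kappa Q(A_t)\kappa$.
\end{lemma}

\begin{proof}
\textit{Step I.} Put $\lambda=\tau^{1-\mu}$ and $A=\lambda B_t$. As forms on
$\vH^2$,
\begin{align*}
\D Q_\tau(A)=\lambda\int\widehat{G_\tau^2}(k)\int_0^1
\e^{\ii\theta kA}(\D B_t)\e^{\ii(1-\theta)kA}\,\dd\theta\,\dd k.
\end{align*}
Replacing $\D B_t$ by $Y_t$ costs $\vO(t^{-1-\epsilon})$. Put
$Y(s)=\e^{\ii sA}Y_t\e^{-\ii sA}$. By Lemma~\ref{lem:DB}, for
$|s|\le4\tau^{1/4}$,
\begin{align}\label{eq:taylorY}
Y(s)=Y_t+\ii s[A,Y_t]+s^2\lambda^2\vO(t^{-3\mu}).
\end{align}
With $k=k_1+k_2$ in the second line, we have
\begin{align*}
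\e^{\ii\theta kA}Y_t\e^{\ii(1-\theta)kA}
&=\e^{\ii kA/2}\,Y\bigl((\theta-\tfrac12)k\bigr)\,\e^{\ii kA/2},\\
G_\tau(A)Y_tG_\tau(A)&=\iint\hat G_\tau(k_1)\hat G_\tau(k_2)\,
\e^{\ii kA/2}\,Y\bigl(\tfrac{k_1-k_2}2\bigr)\,\e^{\ii kA/2}\,\dd k_1\dd k_2.
\end{align*}
Insert \eqref{eq:taylorY} in both. The linear terms integrate to zero by
symmetry, and the terms of order zero give the same integral. Therefore
\begin{align*}
\D Q_\tau(A)=\lambda G_\tau(A)Y_tG_\tau(A)+\vO(t^{3-6\mu})+\vO(t^{-1-\epsilon}).
\end{align*}
Since $\mu>2/3$, this is the first assertion. The second follows from it,
because
\begin{align*}
\partial_\tau\bigl[Q_\tau(\tau^{1-\mu}B_t)\bigr]
=(1-\mu)\tau^{-1}AG(A)^2+O(\tau^{-\infty}),\qquad AG(A)^2\ge0.
\end{align*}

\smallskip\noindent
\textit{Step II.} We have
$\D(f\Theta f)=f(\D\Theta)f+2\Re\bigl((\D f)\Theta f\bigr)$, and Step I covers
the first term. With $q=t^{\mu-1}/\varrho\le t^{-1}$,
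\begin{align*}
\D f=q\Re\bigl(f'(A_t-3)\bigr)-(\varrho'/\varrho)\sigma f'.
\end{align*}
Let $n$ be one of the functions $f,f',\kappa,\sigma^{1/2}\kappa$. Then
$[A_t,n]$ and $[A_t,[A_t,n]]$ are multiplication operators of norm
$O(t^{1-2\mu})$. If $h''\in C_{\rm c}^\infty(\R)$, the Fourier representation
of $h''$ gives
\begin{align}\label{eq:comm}
\|[h(A_t),n]\|\le\|h'\|_\infty\|[A_t,n]\|+\|\widehat{h''}\|_1\|[A_t,[A_t,n]]\|
=O(t^{1-2\mu}).
\end{align}
We replace $\Theta$ by $Q(A_t)$, at the cost of $\vO(t^{-\infty})$, and use
\eqref{eq:comm} with $h(z)=(z-3)Q(z)$ and with $h=Q$. This gives
\begin{align*}
\Re\bigl((\D f)\Theta f\bigr)=q\,\kappa(A_t-3)Q(A_t)\kappa
-(\varrho'/\varrho)\,\sigma^{1/2}\kappa\,Q(A_t)\,\kappa\sigma^{1/2}+\vO(t^{-2\mu}).
\end{align*}
It remains to note that $(z-3)Q(z)\ge-Q(z)\ge0$ and $\varrho'\ge0$.
\end{proof}

The first bound below says that a slow solution has no outgoing part on the
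scale $t^\mu$.

\begin{proposition}\label{prop:rad}
Let $\psi$ be slow with $\|\psi\|_{\vH^2}\le1$, and let $S\subseteq(L,\infty)$
be a compact interval. Then
\begin{subequations}
\begin{align}
\|(1+Q(A_t))\psi(t)\|&\le Ct^{-\epsilon},\label{eq:rad1}\\
\int_1^\infty\|1_S(|\xi|)\psi(t)\|^2\,\frac{\dd t}t&\le C_S,\label{eq:rad2}\\
\lim_{t\to\infty}\|f(r(\xi)-L)\psi(t)\|&=0.\label{eq:rad3}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:mono} and \ref{lem:B0},
\begin{align*}
\inp{\Theta(\tau)}_{\psi(\tau)}
\le\lim_{t\to\infty}\inp{Q_\tau(\tau^{1-\mu}B_t)}_{\psi(t)}+C\tau^{-\epsilon}
=Q_\tau(0)\|\psi\|^2+C\tau^{-\epsilon}.
\end{align*}
Since $Q(0)=-1$ and $0\le1+Q\le1$, we obtain \eqref{eq:rad1}.

By \eqref{eq:rad1} and \eqref{eq:comm},
$-\inp{\kappa Q(A_t)\kappa}_{\psi(t)}=\|\kappa\psi(t)\|^2+O(t^{-\epsilon})$.
So \eqref{eq:kato1} for $f\Theta f$ bounds $\int\|\kappa\psi(t)\|^2\,\dd t/t$.
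On the set $|\xi|\in S$ the variable $\sigma=r(\xi)-L$ stays in a compact
subset of $(0,\infty)$. Choosing $f$ with $\kappa>0$ there proves
\eqref{eq:rad2}.

Finally take the constant $\varrho=T^\mu$ and integrate from $t_0$ to $T$:
\begin{align*}
\inp{f\Theta f}_{\psi(T)}\ge\inp{f\Theta f}_{\psi(t_0)}-Ct_0^{-\epsilon}.
\end{align*}
Let $T\to\infty$ with $t_0$ fixed. The first term on the right tends to $0$ by
dominated convergence. At time $T$ we have $\sigma=r(\xi)-L$, and the left-hand
side is $-\|f\psi(T)\|^2+o(1)$ by \eqref{eq:rad1} and \eqref{eq:comm}. Letting
$t_0\to\infty$ gives \eqref{eq:rad3}.
\end{proof}

By density \eqref{eq:rad3} holds for all slow vectors. So the lower limit in
\eqref{eq:slow} is a limit for them, and they form a closed subspace. This
subspace reduces $H^+$.

\begin{corollary}\label{cor:compare}
Let $W$ and $\tilde W$ be admissible, with
$\int_1^\infty\sup_{|\xi|\le\Lambda}|W-\tilde W|\,\dd t<\infty$. Then every
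slow solution for $W$ is asymptotic to a slow solution for $\tilde W$.
\end{corollary}

\begin{proof}
Let $\tilde U$ be the propagator for $\tilde W$. It suffices to show that
$\tilde U(t)^*\psi(t)$ converges for slow $\psi\in\vH^2$. Choose $f=1$ on
$[1,\infty)$ and put $J=f\Theta f-\Theta$. By \eqref{eq:rad1} and
\eqref{eq:rad3}, $J\psi(t)-\psi(t)\to0$.

The operator $\Theta$ enlarges supports by $o(t^\mu)$. For large $t$ it follows
that $J$ annihilates functions supported in $\{\sigma\ge2\}$. As $J$ is
self-adjoint, its range consists of functions supported in
$\{|\xi|\le\Lambda\}$. Hence $\|(\tilde W-W)J\|$ is integrable. For
$\phi\in\vH^2$,
\begin{align*}
\tfrac{\dd}{\dd t}\inp{\tilde U(t)\phi,J\psi(t)}
=\bigl\langle\tilde U(t)\phi,\bigl(\D(f\Theta f)-\D\Theta+\ii(\tilde W-W)J\bigr)\psi(t)\bigr\rangle.
\end{align*}
Lemma~\ref{lem:mono} and \eqref{eq:kato2} show that $\tilde U(t)^*J\psi(t)$
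converges in $\vH^{-2}$. The same then holds for $\tilde U(t)^*\psi(t)$. The
latter is bounded in $\vH^2$, so it converges in $\vH$.
\end{proof}

The next fact is known \cite{De,SS2}. We include the short proof.

\begin{lemma}\label{lem:pp}
The space of slow vectors is spanned by eigenvectors of $H^+$.
\end{lemma}

\begin{proof}
Let $O$ be an open set as in Theorem~\ref{thm:mourre}. Let $\psi$ be slow, with
$\psi=h(H^+)\psi$ for some $h\in C_{\rm c}^\infty(O)$. Since $\mathcal T$ is
countable, it suffices to show that $\psi=0$. Put $\chi_t=\chi(|x|/t)$. Both
$\psi$ and $H^+\psi$ are slow. By \eqref{eq:H+} it follows that
$(1-\chi_t)\psi(t)$ and $(1-h(H))\psi(t)$ tend to $0$ in $\vH^2$. Moreover
$\chi_t\,x\cdot\nabla W=O(t^{-\mu})$. Therefore
\begin{align*}
\tfrac{\dd}{\dd t}\inp{\chi_tA_0\chi_t}_{\psi(t)}
=\inp{\ii[H,A_0]}_{h(H)\psi(t)}+o(1)\ge c\|\psi\|^2+o(1).
\end{align*}
But $\inp{\chi_tA_0\chi_t}_{\psi(t)}=o(t)$ by slowness.
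\end{proof}

\subsection{A Rellich type bound}

We now assume the hypotheses of Theorem~\ref{thm:internal}. For
$1\le T\le\infty$ put
\begin{align*}
W_T(t,x)=\chi(t/T)\,\chi(|\xi|/\Lambda)\,F(t)\cdot x,\qquad
w=|\xi|^{1/2}\,1_{[0,2\Lambda]}(|\xi|).
\end{align*}
The functions $W_T$ are admissible, uniformly in $T$. For $j\ge0$ they satisfy
\begin{subequations}
\begin{align}
t^{1+j}|\partial_t^jW_T|&\le C_jw^2,\label{eq:W1}\\
t^{1+j}|\partial_t^jW_T|&\le t^{1+\mu+j}|F^{(j)}(t)|\,w^2
+C_j1_{[\Lambda,2\Lambda]}(|\xi|)\quad\text{for }t\le T.\label{eq:W2}
\end{align}
\end{subequations}
Note that $w\le2\Lambda$ and $w^2\le2\Lambda$. Integrating first in $t$, we
find for every fixed $\phi\in\vH$
\begin{align}\label{eq:hardy}
\int_1^\infty\|w\phi\|^2\,\frac{\dd t}t\le\frac{2\Lambda}\mu\|\phi\|^2.
\end{align}
Our aim is a bound like \eqref{eq:hardy} for solutions that depend on time.

Let $U$ and $H^+$ refer to $W_T$. A \emph{threshold solution} for $W_T$ is a
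function $\psi(t)=\e^{\ii tE}U(t)\psi$, where $\psi$ is slow and
$H^+\psi=E\psi$. It solves
\begin{align}\label{eq:thr}
\ii\partial_t\psi=(H-E+W_T)\psi.
\end{align}
Let $U_E(t,s)$ be the propagator of \eqref{eq:thr}, and put
$\psi^{[k]}=t^k\partial_t^k\psi/k!$.

\begin{lemma}\label{lem:smooth}
Threshold solutions are smooth $\vH$-valued functions. Uniformly in $T$ and $E$
they satisfy $\|\psi^{[k]}(t)\|\le C_k\|\psi\|$, and for $k\ge1$
\begin{align}\label{eq:duhamel}
\psi^{[k]}(t)=\ii\sum_{j=1}^k\int_t^\infty\Bigl(\frac ts\Bigr)^kU_E(t,s)\,
\frac{s^{1+j}\partial_s^jW_T(s)}{j!}\,\psi^{[k-j]}(s)\,\frac{\dd s}s.
\end{align}
\end{lemma}

\begin{proof}
Let $\phi$ be a continuous solution, in the Duhamel sense, of
$(\ii\partial_t-H+E-W_T)\phi=g$. Assume that $g\in C^1$, that
$\|g'(t)\|+t^{-2}\|\phi(t)\|=O(t^{-2})$, and that $\phi(t+h)-\phi(t)\to0$ as
$t\to\infty$ for each $h>0$. Solving the equation for this difference backwards
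from infinity gives
\begin{align*}
\phi(t+h)-\phi(t)=\ii\int_t^\infty U_E(t,s)\Bigl(
\bigl(W_T(s+h)-W_T(s)\bigr)\phi(s+h)+g(s+h)-g(s)\Bigr)\dd s.
\end{align*}
Divide by $h$ and let $h\downarrow0$. We find that $\phi\in C^1$ and
\begin{align*}
\phi'(t)=\ii\int_t^\infty U_E(t,s)\bigl((\partial_sW_T)\phi+g'\bigr)(s)\,\dd s.
\end{align*}
This applies to $\phi=\psi$ with $g=0$, since $\psi'(t)\to0$ by \eqref{eq:H+}.
It then applies successively to $\phi=\psi',\psi'',\dots$. At each step it
yields \eqref{eq:duhamel}, and \eqref{eq:W1} yields the bound on $\psi^{[k]}$
that is needed for the next step.
\end{proof}

\begin{proposition}\label{prop:rellich}
There is $C>0$ such that for all $T\in[1,\infty]$ and all threshold solutions
for $W_T$ with $\|\psi(1)\|_{\vH^2}\le1$,
\begin{align}\label{eq:rellich}
\int_1^T\|w\psi(t)\|^2\,\frac{\dd t}t\le C.
\end{align}
\end{proposition}

\begin{proof}
Suppose not. Then there are threshold solutions $\psi_n$ for $W_{T_n}$,
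normalized as above, and finite $t_n\le T_n$ such that
\begin{align*}
a_n^2:=\int_1^{t_n}\|w\psi_n(t)\|^2\,\frac{\dd t}t\to\infty.
\end{align*}
For a uniformly bounded sequence $\phi=(\phi_n)$ of $\vH$-valued functions on
$[1,\infty)$ define
\begin{align*}
\sn{\phi}=\limsup_{n\to\infty}\,a_n^{-1}
\Bigl(\int_1^{t_n}\|\phi_n(t)\|^2\,\frac{\dd t}t\Bigr)^{1/2}\in[0,\infty].
\end{align*}
This quantity obeys the triangle inequality. It does not change if the $\phi_n$
are altered on sets of bounded $\dd t/t$-measure. For $\lambda\ge1$ write
$\phi_\lambda=(\phi_n(\lambda\,\cdot))$. The integrals for $\phi$ and
$\phi_\lambda$ differ by $O(\ln\lambda)$, uniformly in $n$. Hence
$\sn{\phi_\lambda}=\sn\phi$, and Minkowski's inequality may be used for
integrals over compact sets of $\lambda$.

We write $\psi=(\psi_n)$, $\gamma_0=\sn{w\psi}=1$ and $\gamma_k=\sn{\psi^{[k]}}$
for $k\ge1$. Below $S$ denotes a compact interval in $(0,\infty)$, and
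$1_S=1_S(|\xi|)$. Dilation invariance gives
\begin{align}\label{eq:shift}
\sn{1_S\psi_\lambda}=\sn{1_{\lambda^{-\mu}S}\,\psi}.
\end{align}
Taylor's formula with integral remainder gives, for $k\ge1$,
\begin{align}\label{eq:taylor}
\sn{\psi_\lambda-\psi}\le\gamma_1\ln\lambda,\qquad
\sn{\psi_\lambda-\textstyle\sum_{j<k}(\lambda-1)^j\psi^{[j]}}\le(\lambda-1)^k\gamma_k.
\end{align}

\smallskip\noindent
\textit{Step I. All $\gamma_k$ are finite.} For $t\le t_n$ the part $s\ge t_n$
of \eqref{eq:duhamel} is $O((t/t_n)^k)$, so it does not contribute to
$\gamma_k$. The other part is bounded by a multiplicative convolution with a
kernel of $L^1$-norm $1/k$. Thus
\begin{align}\label{eq:rec}
\gamma_k\le\sum_{j=1}^k\frac1{j!}\,\sn{t^{1+j}(\partial_t^jW_\infty)\psi^{[k-j]}}.
\end{align}
By \eqref{eq:W1} this implies $\gamma_k\le C_k\sum_{j<k}\gamma_j$. For the term
$j=k$ of \eqref{eq:rec} we used $w^2\le2\Lambda w$.

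\smallskip\noindent
\textit{Step II. Vanishing of derivatives.} Call $\alpha>0$ \emph{null} if
$\sn{1_S\psi}=0$ for all $S\subseteq(\alpha,\infty)$. By \eqref{eq:rad2} the
number $L$ is null. We claim that for null $\alpha$
\begin{align}\label{eq:vanish}
\sn{1_S\psi^{[k]}}=0\quad\text{for all }k\ge0\text{ and all }S\subseteq(\alpha,\infty).
\end{align}
Indeed $\sn{1_S\psi_\lambda}=0$ for $\lambda$ close to $1$, by
\eqref{eq:shift}. If \eqref{eq:vanish} holds for all orders below $k$, then
\eqref{eq:taylor} gives
$(\lambda-1)^k\sn{1_S\psi^{[k]}}\le(\lambda-1)^{k+1}\gamma_{k+1}$. Now let
$\lambda\downarrow1$.

\smallskip\noindent
\textit{Step III. Two inequalities.} Insert \eqref{eq:W2} in \eqref{eq:rec}.
Since $\Lambda>L$, the terms with $1_{[\Lambda,2\Lambda]}$ vanish by Step II.
We are left with
\begin{align}\label{eq:rec2}
\gamma_k\le2\Lambda\sum_{j=1}^kM_j\gamma_{k-j}.
\end{align}
Next split $w\psi$ at $|\xi|=2\Lambda\lambda^{-\mu}$. After the substitution
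$t\to\lambda t$ the inner part becomes $\lambda^{-\mu/2}w\psi_\lambda$. With
\eqref{eq:taylor} we get, for all $\lambda>1$,
\begin{align}\label{eq:split}
1\le\lambda^{-\mu/2}\bigl(1+2\Lambda\gamma_1\ln\lambda\bigr)
+2\Lambda\,\sn{1_{[2\Lambda\lambda^{-\mu},2\Lambda]}\psi}.
\end{align}

\smallskip\noindent
\textit{Step IV. Conclusion under (\ref{item:an}).} Put $D=(1+2\Lambda)M$. Then
$2\Lambda\sum_{j\ge1}(M/D)^j=1$, so \eqref{eq:rec2} gives $\gamma_k\le D^k$ by
induction. Let $\lambda_0=1+(2D)^{-1}$, let $\alpha$ be null, and let
$S\subseteq(\alpha,\infty)$. By \eqref{eq:taylor} and \eqref{eq:vanish},
$\sn{1_S\psi_{\lambda_0}}\le2^{-k}$ for every $k$. By \eqref{eq:shift} the
number $\lambda_0^{-\mu}\alpha$ is null. Iterating, every $\alpha>0$ is null.
So the last term of \eqref{eq:split} vanishes, and letting $\lambda\to\infty$
gives a contradiction.

\smallskip\noindent
\textit{Step V. Conclusion under (\ref{item:small}).} By \eqref{eq:rec2},
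$\gamma_1\le(15\Lambda)^{-1}$. Since $L$ is null, \eqref{eq:shift} and
\eqref{eq:taylor} give
\begin{align*}
\sn{1_{[2\Lambda\lambda^{-\mu},2\Lambda]}\psi}
=\sn{1_{[2\Lambda,2\Lambda\lambda^{\mu}]}\psi_\lambda}\le\gamma_1\ln\lambda.
\end{align*}
Take $\lambda^{\mu/2}=2$, so that $\ln\lambda<3\ln2$. Then \eqref{eq:split}
gives $1\le\frac12+\frac15\ln\lambda<1$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:internal}}\label{subsec:internal}

For $|\xi|\le\Lambda$ we have $W-W_\infty=O(t^{\mu-2})$. By
Corollary~\ref{cor:compare}, used in both directions, we may assume that
$W=W_\infty$.

\smallskip\noindent
\textit{Step I. Convergence.} By Lemma~\ref{lem:pp} it suffices to show that a
threshold solution $\psi(t)$ of energy $E$ converges to a vector in
$\ker(H-E)$. By Proposition~\ref{prop:rellich},
\begin{align*}
\eta(t):=\Bigl(\int_t^\infty\|w\psi(s)\|^2\,\frac{\dd s}s\Bigr)^{1/2}\to0.
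\end{align*}
By \eqref{eq:W1} we have $|\inp{\phi,W\psi}|\le Ct^{-1}\|w\phi\|\|w\psi\|$.
Together with \eqref{eq:hardy} this gives
\begin{align}\label{eq:orth}
\Bigl\|\int_{t_0}^\tau W(t)\psi(t)\,\dd t\Bigr\|\le C\eta(t_0)\quad\text{for all }\tau\ge t_0.
\end{align}
From \eqref{eq:duhamel} we get $t\|\psi'(t)\|\le C\eta(t)$. The function
$t\|W\psi(t)\|$ is square integrable and Lipschitz in $\ln t$, so it also tends
to zero. By \eqref{eq:thr},
\begin{align}\label{eq:energy}
t\|(H-E)\psi(t)\|\to0.
\end{align}

Let $R_\tau=(1+\ii\tau(H-E))^{-1}$. Integrate \eqref{eq:thr}, apply $R_\tau$
and use \eqref{eq:orth}:
\begin{align*}
\|R_\tau(\psi(\tau)-\psi(t_0))\|\le C\eta(t_0)
+\int_{t_0}^\tau\min\bigl\{\tau^{-1}\|\psi\|,\|(H-E)\psi(t)\|\bigr\}\,\dd t.
\end{align*}
Split the integral at $\delta\tau$. By \eqref{eq:energy} it is at most
$\delta\|\psi\|+o(1)\ln(1/\delta)$ for every $\delta\in(0,1)$, so it tends to
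$0$ as $\tau\to\infty$. Also $(1-R_\tau)\psi(\tau)\to0$ by \eqref{eq:energy},
and $R_\tau\to1_{\{E\}}(H)$ strongly. Therefore
\begin{align*}
\limsup_{\tau\to\infty}\|\psi(\tau)-1_{\{E\}}(H)\psi(t_0)\|\le C\eta(t_0).
\end{align*}
Since $t_0$ is arbitrary, $\psi(\tau)$ is Cauchy, and its limit lies in
$\ker(H-E)$.

\smallskip\noindent
\textit{Step II. Every eigenvector is a limit.} Let $Hu=Eu$. For finite $T$ let
$\psi_T$ be the solution of \eqref{eq:thr} that equals $u$ for $t\ge2T$. It is
a threshold solution for $W_T$, and $\|\psi_T(1)\|_{\vH^2}$ is bounded in $T$.
The interval $[T,2T]$ adds only a bounded amount to \eqref{eq:rellich}. Since
$\frac{\dd}{\dd t}\inp{u,\psi_T}=-\ii\inp{u,W_T\psi_T}$ and
$\|\psi_T(t)\|=\|u\|$, we obtain
\begin{align*}
\|\psi_T(t)-u\|^2=2\Re\inp{u,u-\psi_T(t)}
\le C\Bigl(\int_t^\infty\|wu\|^2\,\frac{\dd s}s\Bigr)^{1/2}.
\end{align*}
The right-hand side does not depend on $T$, and it tends to $0$ as $t\to\infty$
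by \eqref{eq:hardy}. For $T,T'\ge t$ we have
$\|\psi_T(1)-\psi_{T'}(1)\|=\|\psi_T(t)-\psi_{T'}(t)\|$. So $\psi_T$ converges,
as $T\to\infty$, to a solution of \eqref{eq:thr} with $T=\infty$ that tends to
$u$. Such a solution is slow. By linearity and density the same holds for every
vector in the pure point subspace. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and \ref{thm:fast}}

By complex conjugation it suffices to consider $t\to+\infty$. The case
$X_a=\{0\}$ is Theorem~\ref{thm:cluster} (i). For any other $a$, fix a compact
set $K\subseteq Z_a$, or $K\subseteq Z_a'$ in the case of
Theorem~\ref{thm:fast}. Let $I(t,x)$ be as in Theorem~\ref{thm:cluster} (ii).

\smallskip\noindent
\textit{Step I.} We show that every solution for one of the Hamiltonians
\begin{align}\label{eq:two}
H_a+I(t,x),\qquad H_a+I(t,tp_a+x^a)
\end{align}
is asymptotic to a solution for the other. Put $y=x_a-tp_a$. For both
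Hamiltonians the Heisenberg derivative of $y$ is $O(t^{-\mu})$. Hence
$\|y\psi(t)\|=O(t^{1-\mu})$ for a dense set of initial values. Since
$[x_a,p_a]$ is a constant, for $k\in X_a$
\begin{align}\label{eq:bch}
\|(\e^{\ii k\cdot x_a}-\e^{\ii tk\cdot p_a})\phi\|\le|k|\,\|y\phi\|+\tfrac12tk^2\|\phi\|.
\end{align}
The Fourier transform of $I$ in $x_a$ satisfies
$\int|k|^n\sup_{x^a}|\hat I|\,\dd k=O(t^{-\mu-n})$. So the difference of the
operators \eqref{eq:two}, applied to $\psi(t)$, is $O(t^{-2\mu})$. This is
integrable, and the claim follows. The bound \eqref{eq:bch} also shows that
$(g(x_a/t)-g(p_a))\psi(t)\to0$ for all solutions and all
$g\in C_{\rm c}^\infty(X_a)$.

\smallskip\noindent
\textit{Step II.} The second operator in \eqref{eq:two} commutes with $p_a$.
Its fibre at $p_a=v\in K$ is
\begin{align*}
\tfrac12v^2+I_a(tv)+H^a+W^v(t,x^a);\quad W^v(t,x^a)=I(t,tv+x^a)-I(t,tv).
\end{align*}
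The function $W^v$ is admissible, and it has the form required in
Theorem~\ref{thm:internal} with
\begin{align*}
F(t)=\sum_{b\not\le a}\bigl(\nabla V_b^{\rm l}(tv^b)\bigr)^a.
\end{align*}
All $v^b$ in this sum are non-zero. Under Condition~\ref{cond:2}, hypothesis
(\ref{item:an}) of Theorem~\ref{thm:internal} follows from \eqref{eq:an}. Under
Condition~\ref{cond:1} alone we have $M_1\le C\sum_{b\not\le a}|v^b|^{-1-\mu}$.
So hypothesis (\ref{item:small}) holds on $Z_a'$ for a $v_0$ that depends only
on $H$. In both cases Theorem~\ref{thm:internal} applies to $H^a+W^v$ for every
$v\in K$. (If $X^a=\{0\}$, its conclusion is trivial.)

\smallskip\noindent
\textit{Step III.} Let $\psi\in\Ran1_K(P^+)$. By Theorem~\ref{thm:cluster} and
Step I, $\e^{-\ii tH}\psi$ is asymptotic to a solution $\phi(t)$ for the second
operator in \eqref{eq:two}, and $\phi(t)$ has velocity in $K$. By the last
statement of Step I its fibres vanish for almost all $v\notin K$. Since
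$K\subseteq X_a$, Fatou's lemma shows that almost all fibres are slow. By
Theorem~\ref{thm:internal} and dominated convergence,
$\e^{\ii S_a(t)}\phi(t)$ converges to some $\phi^+\in\Ran\Pi^a1_K(p_a)$. Thus
the limit \eqref{eq:wave} exists on $\phi^+$, and $\psi=\Omega_a^+\phi^+$.

Conversely, let $\phi^+\in\Ran\Pi^a1_K(p_a)$. By the second part of
Theorem~\ref{thm:internal} and dominated convergence, $\e^{-\ii S_a(t)}\phi^+$
is asymptotic to a solution for the second operator in \eqref{eq:two}. Its
fibres are slow and vanish outside $K$, so it has velocity in $K$. By Step I
and Theorem~\ref{thm:cluster} it is asymptotic to $\e^{-\ii tH}\psi$ for some
$\psi\in\Ran1_K(P^+)$.

Both theorems follow by exhausting $Z_a$, respectively $Z_a'$, with compact
sets. Here we use that $Z_a$ has full measure in $X_a$ and that the sets $Z_a$
partition $X$. \qed

\subsection{Open problems}

We have not proved completeness for every symbol of order $-(\sqrt3-1)$. The
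case left open is that of slowly separating clusters and tails that violate
\eqref{eq:an}. That bound enters only in Step IV of the proof of
Proposition~\ref{prop:rellich}, where it gives unique continuation in time.
Since Theorem~\ref{thm:internal} is needed only for almost every $v$, it may be
possible to replace it by an averaging over $v$.

The restriction $\mu>2/3$ for repulsive tails comes from the double commutator
in Lemma~\ref{lem:mono}, and we do not claim that it is optimal. Our method
gives no information on attractive pure powers with $\mu<\sqrt3-1$, because the
truncated perturbation is then larger than $1/t$ by a power of $t$.

\end{document}
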